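# The Clifford torus in ℂP² minimizes area in its Hamiltonian isotopy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Oh's conjecture for the complex projective plane: no Hamiltonian diffeomorphism decreases the area of the Clifford torus. We also determine the equality case. The result follows from a stronger statement about Legendrian isotopies in the lens space $S^5/\mathbb Z_3$.

## 1. Introduction

Give $\mathbb{CP}^2$ the Fubini–Study metric of holomorphic curvature 4. The Clifford torus $\mathbb T=\{|z_1|=|z_2|=|z_3|\}$ has area $4\pi^2/(3\sqrt3)$. Oh proved that it is Hamiltonian stable and conjectured that it minimizes area in its Hamiltonian isotopy class [O1, O2].

**Theorem 1.** *Every Hamiltonian diffeomorphism $\phi$ of $\mathbb{CP}^2$ satisfies*
$$\operatorname{Area}(\phi(\mathbb T))\ge \frac{4\pi^2}{3\sqrt3}.$$
*Equality holds if and only if $\phi(\mathbb T)$ is a unitary image of $\mathbb T$.*

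### Previous results

The best previous bound I know is Goldstein's, $\operatorname{Area}(\phi(\mathbb T))\ge\frac3\pi\operatorname{Area}(\mathbb T)$ [G]. It combines Floer theory with integral geometry. That method is sharp for $\mathbb{RP}^n$ (Kleiner–Oh [O1]) and for the product of equators in $S^2\times S^2$ [IOS], but not for $\mathbb T$. See [DE] for a recent account of the problem.

In 2026, Wang, Xie and Zhao [WXZ] proved $\operatorname{Area}+\frac12\int|H|^2\ge\operatorname{Area}(\mathbb T)$ for Lagrangian tori. Luo, Ma and Yin [LMY] proved that $\mathbb T$ is the only embedded minimal Lagrangian torus. These results identify a smooth area minimizer if one exists, but they do not give existence. The same obstacle is noted for $\mathbb C^2$ in [LY]. We do not treat $\mathbb C^2$, or $\mathbb{CP}^n$ with $n\ge3$.

### The method

Dorfmeister, Kobayashi and Ma [DKM] normalize the lift to $S^5$ of a surface in $\mathbb{CP}^2$ by requiring its frame to have determinant one. The normalized lift is unique up to a cube root of unity, and it is horizontal for minimal Lagrangian surfaces. So its natural target is $N=S^5/G$, where $G$ is the group of cube roots of unity. We pose the variational problem there. Put
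$$\Lambda_0=\{z\in S^5:\ |z_1|=|z_2|=|z_3|,\ z_1z_2z_3>0\}.$$
Let $\mathcal C$ be the set of images of $\Lambda_0$ under $G$-equivariant contact isotopies of $S^5$.

**Theorem 2.** *Every $\Lambda\in\mathcal C$ has area at least $4\pi^2/\sqrt3$, with equality if and only if $\Lambda$ is a unitary image of $\Lambda_0$.*

Theorem 1 follows. Indeed, a Hamiltonian isotopy lifts to an $S^1$-equivariant contact isotopy, and the image of $\Lambda_0$ is a threefold Riemannian cover of $\phi(\mathbb T)$.

Without equivariance the infimum would be zero. With only Hamiltonian variations there would be no monotonicity formula. The group $G$ gives both a positive infimum and a monotonicity formula. Throughout,
$$M=\inf_{\mathcal C}\operatorname{Area}\le 4\pi^2/\sqrt3<8\pi.$$

### Conventions

Write $\langle z,z'\rangle=\sum z_j\bar z'_j$ and $\xi_z=z^\perp$. An oriented Legendrian plane $P\subset\xi_z$ with orthonormal basis $e_1,e_2$ has angle $e^{i\beta}=\det(z,e_1,e_2)$. A Legendrian surface has mean curvature $i\nabla\beta$.

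A function $h$ generates the contact field $X_h=2h\,iz+i\nabla^\xi h$. Set
$$\mathcal Dh(z,P)=-\operatorname{div}_PX_h=-\operatorname{div}_P(i\nabla^\xi h).$$
A varifold $W$ carried by Legendrian planes is called *stationary* in an open set if $\int\mathcal Dh\,dW=0$ for all $h$ compactly supported there. For a smooth surface this means $\Delta\beta=0$. We write $\|W\|$ for the mass measure, and $|T|$ for the varifold of a current or surface $T$.

We use standard geometric measure theory [F] and microlocal sheaf theory [KS]. We also use the following regularity theorem of Pigati and Rivière, which extends work of Schoen and Wolfson [SW].

**Theorem PR** ([PR], case of multiplicity one). *Let $f$ be a nonconstant, continuous, weakly conformal, horizontal $W^{1,2}$ map from a closed connected Riemann surface to a closed Sasakian 5-manifold. Suppose that, for almost every smooth domain $\omega$, the varifold of $f|_\omega$ is stationary outside $f(\partial\omega)$. Then $f$ is a smooth immersion away from finitely many branch points and Schoen–Wolfson conical singularities.*

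At a branch point the tangent cone is a multiple plane. A Schoen–Wolfson cone is, up to rotation and multiplicity, the cone in $\mathbb C^2$ over $(\sqrt l\,e^{ik\vartheta},i\sqrt k\,e^{-il\vartheta})$, where $k\ne l$ are coprime positive integers. Its angle has degree $k-l\neq0$.

## 2. Two rigidity lemmas

**Lemma 2.1.** *$M>0$.*

*Proof.* Let $Y=\{|z_1|=|z_2|=|z_3|\}\subset S^5$. We show that every $\Lambda\in\mathcal C$ meets $Y$. Since $\mathcal C$ is $SU(3)$-invariant, the projection of $\Lambda$ then meets every $g\mathbb T$. The Poincaré formula of integral geometry therefore bounds its area from below.

Suppose $\phi(\Lambda_0)\cap Y=\emptyset$, and put $\vartheta=\arg(z_1z_2z_3)$. Then $\phi(Y\cap\{|\vartheta|\le\delta\})$ misses $Y$ for some $\delta>0$. Let $\Phi$ be the homogeneous symplectic lift of $\phi$ to $\mathbb C^3\setminus0$. For a positive function $F$ on the circle with mean 1, put
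$$L_F=\{|z_1|^2=|z_2|^2=|z_3|^2=F(\vartheta)\}.$$
A Hamiltonian depending only on $\vartheta$ moves $L_1$ to $L_F$. If $F$ is small enough for $|\vartheta|\ge\delta$, then $\Phi(L_F)\cap L_1=\emptyset$. Thus a $G$-equivariant Hamiltonian isotopy displaces $L_1$ inside $\mathbb C^3\setminus0$.

We now add a variable, in the spirit of [AM]. The same Hamiltonian, suitably cut off, displaces $L=\{|z_1|=\dots=|z_4|=1\}/G$ inside $\{z\in\mathbb C^4:|z|>1\}/G$.

By symplectic cutting, this manifold is the complement of the zero section in $\mathcal O(-3)\to\mathbb{CP}^3$. The facet functions of that toric manifold are $|z_j|^2$ and $(|z|^2-1)/3$. All of them equal 1 on $L$, so $L$ is the monotone toric fibre. But the monotone fibre of $\mathcal O(-k)\to\mathbb{CP}^m$ is nondisplaceable for $1\le k\le m$ [RS, Rit]. ∎

**Lemma 2.2.** *Let $\Lambda_i$ be images of $\Lambda_0$ under contact isotopies of $S^5$, not necessarily equivariant. Suppose that in an open set they converge, as varifolds and as currents, to a smooth properly embedded oriented surface $\Gamma$ with multiplicity one. Then $\beta$ has a continuous real-valued branch on $\Gamma$.*

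*Proof.* Regard $J^1\mathbb R^3=\{(q,p,u)\}$ as the set of codirections $du-p\,dq$ on $\mathbb R^4$. A Legendrian $\Lambda\subset S^5$ gives the Legendrian
$$\hat\Lambda=\{(q,p,q\cdot p/2):q+ip\in\mathbb R_{>0}\Lambda\}.$$

*Step 1: a sheaf on $\hat\Lambda_0$.* We use a conical form of the tetrahedral sheaf of [TZ].

Write $q_j+ip_j=re^{i\theta_j}$ with $\sum\theta_j=0$. The vectors $(\cos\theta_j)$ form the boundary of the convex body of $3\times3$ correlation matrices, and each determines $\theta$ up to sign. Hence $q:\hat\Lambda_0\to\mathbb R^3\setminus0$ is a branched double cover. Its Jacobian is $\pm r^2(1-\prod\cos\theta_j)$, so it branches only along the four rays where $p=0$.

The height is $u=-r^2\prod\sin\theta_j$. It changes sign across the cones over the six edges of a tetrahedron. So the front is $u=\pm g(q)$, where $g\ge0$ is locally Lipschitz and $|\nabla g|=|p|$ almost everywhere.

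For each face $a$, put $g_a=g$ on the cone over that face and $g_a=-g$ elsewhere. Choose four distinct lines $\ell_a\subset\mathbb C^2$. Let $\mathcal F$ be the image of
$$\bigoplus_a\ell_a\otimes\mathbb C_{\{u<g_a\}}\longrightarrow\mathbb C^2_{\mathbb R^4}.$$

Over an open face, the rank of $\mathcal F$ changes by one at each sheet. Near an interior point of an edge cone, $\mathcal F$ is the direct sum of the constant sheaves below the two smooth sheets. Finally, the kernel of the displayed map is $\mathbb C^2_{\{u<-g\}}$. The local Lipschitz constants of $g$ and $g_a$ tend to zero at the four rays and at the origin, so the microsupport there lies in $\{p=u=0\}$.

Thus the microsupport of $\mathcal F$ at infinity is $\hat\Lambda_0\cup\{0\}$, and $\mathcal F$ is simple along $\hat\Lambda_0$.

*Step 2: transport.* A compactly supported contact isotopy acts on complexes of sheaves, moving microsupports and preserving simplicity [GKS]. Lift the given isotopies homogeneously and cut them off. This gives complexes $\mathcal F_i$ whose microsupport in $\{1/2<|q+ip|<2,\ |u|<5\}$ is $\hat\Lambda_i$, and which are simple there.

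Each $\Lambda_i$ has a real-valued angle $\beta_i$, because $\Lambda_0$ does. Suppose $j^1\varphi$ meets $\hat\Lambda_i$ at $\gamma$, transversally within the contact plane. By [KS, §7.5], the corresponding Morse group of $\mathcal F_i$ is one-dimensional, of degree
$$\pm\beta_i(\gamma)/\pi+\iota(T_\gamma\hat\Lambda_i,D^2\varphi)+\mathrm{const}_i.\tag{2.1}$$
Here $\iota$ is a universal continuous function of transverse pairs.

*Step 3: a local claim.* We claim that each point of $\Gamma$ has a neighbourhood $U$ on which
$$\beta_i-\beta_U-c_i\to0\quad\text{in measure on }\Lambda_i\cap U.$$
Here $c_i$ are constants and $\beta_U$ is a continuous extension of a local branch of the angle of $\Gamma$.

This proves the lemma. On overlaps, the differences of the $\beta_U$ are limits of differences of the constants, so they sum to zero around every loop.

To prove the claim, apply a fixed contact isotopy taking the germ of $\hat\Gamma$ to the zero section at $0$. This changes angles by a fixed continuous real function of the tangent plane. Choose a smooth nonincreasing $b$ with $b(0)=1$ and $b=0$ on $[1/2,\infty)$. For small $\delta$, set
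$$\varphi_s(q)=|q|^2+\delta^2\bigl(1-2s\,b(|q|^2/\delta^2)\bigr).$$
The chain $D=\{j^1\varphi_s(q):|q|\le\delta,\ 0\le s\le1\}$ meets the zero section once, transversally, and $\partial D$ misses it.

The maps $(q,u)\mapsto(q+q_0,u+p_0\cdot q+u_0)$ form a seven-dimensional group acting simply transitively on $J^1\mathbb R^3$. Let $\sigma$ range over a small ball $B$ about its identity. Let $n_i(\sigma)$ count the intersections of $\hat\Lambda_i$ with $\sigma D$, and let $Z_i$ be the set of $\sigma$ for which $\hat\Lambda_i$ meets $\sigma\partial D$.

Varifold convergence and the area formula give $\int_Bn_i\to|B|$ and $\mathcal H^6(Z_i)\to0$. They also show that the signed intersection number has total variation tending to zero. By convergence of currents, its mean tends to $\pm1$. Hence $n_i\to1$ in $L^1(B)$. By the relative isoperimetric inequality, one component $B_i$ of $B\setminus Z_i$ has measure $|B|-o(1)$.

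Consider the relative cohomology
$$H^*\bigl(\sigma\{u<\varphi_0\},\ \sigma\{u<\varphi_1\};\ \mathcal F_i\bigr).$$
It is constant on $B_i$. Indeed, by excision it depends only on the bounded lens between the two graphs. A small change of $\sigma$ can therefore be realized by $C^1$-small changes of the two functions, supported near the lens. Their jets avoid the microsupport, so the noncharacteristic deformation lemma [KS, 2.7.2] applies.

If $n_i(\sigma)=1$ and the intersection is transverse, the same lemma identifies this cohomology with the Morse group at the intersection. Thus (2.1) takes a single value for all $\sigma$ outside a set of measure $o(1)$. The tangent planes converge in measure and $n_i\to1$ in $L^1$, so the area formula gives the claim. ∎

## 3. A minimizing sequence with positive density

The following test functions are spherical versions of those in [SW, Riv]. For $|a|<1$, write $\log(1-\langle z,a\rangle)=\ell+i\alpha_a$. We use the same notation for $|a|=1$, away from $z=a$.

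The Cauchy–Riemann equations give $i\nabla^\xi\alpha_a=-\nabla^\xi\ell$. Hence
$$\mathcal D\alpha_a=|\nabla^P\alpha_a|^2-|\nabla^P\ell|^2+2\operatorname{Re}\frac{\langle z,a\rangle}{1-\langle z,a\rangle}.$$
Since $(z,e_1,e_2)$ is unitary,
$$|\nabla^P\ell|^2+|\nabla^P\alpha_a|^2=\frac{|a|^2-|\langle z,a\rangle|^2}{|1-\langle z,a\rangle|^2}.$$
Therefore
$$\mathcal D\alpha_a=2|\nabla^P\alpha_a|^2+\frac{1-|a|^2}{|1-\langle z,a\rangle|^2}-1.\tag{3.1}$$
In particular, every stationary $W$ in $S^5$ satisfies
$$\int\Bigl(2|\nabla^P\alpha_a|^2+\frac{1-|a|^2}{|1-\langle z,a\rangle|^2}\Bigr)dW=\|W\|(S^5).\tag{3.2}$$

We use the metric $d(x,y)=|1-\langle x,y\rangle|^{1/2}$ and its closed balls $B_r(x)$. Put $\Theta_W(x,r)=\|W\|(B_r(x))/r^2$. Let $|h|_k$ be the pointwise size of the horizontal derivatives of $h$ of order at most $k$.

For $2s\le r\le1/10$, put $h_{x,s,r}=\chi\,\alpha_{(1-s^2)x}$. Here $\chi$ is a fixed smooth function of $d(x,\cdot)/r$, equal to 1 on $B_{r/2}(x)$ and supported in $B_r(x)$. Then
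$$|h_{x,s,r}|_k\le C(s+d(x,\cdot))^{-k}.$$
By (3.1), every Legendrian varifold satisfies
$$\Theta_W(x,s)\le C\Theta_W(x,r)+C\Bigl|\int\mathcal Dh_{x,s,r}\,dW\Bigr|.\tag{3.3}$$

**Lemma 3.1.** *There is a minimizing sequence $\Lambda_i\in\mathcal C$ whose varifold limit $V$ is stationary and satisfies $\liminf_{r\to0}\Theta_V(x,r)>0$ for $\|V\|$-almost every $x$.*

*Proof.* Any limit of a minimizing sequence minimizes mass under equivariant contact isotopies. Averaging Hamiltonians over $G$ shows that it is stationary.

To obtain positive density we use a curvature penalty and Struwe's monotonicity trick, as in Rivière's viscosity method [Riv]. Let $\mathrm{II}$ be the second fundamental form of the projection of $\Lambda$ to $\mathbb{CP}^2$. Put
$$E_\epsilon(\Lambda)=\int_\Lambda(1+\epsilon|\mathrm{II}|),\qquad e(\epsilon)=\inf_{\mathcal C}E_\epsilon.$$
Then $e(\epsilon)\downarrow M$. The differences $e(2^{-k})-e(2^{-k-1})$ are summable. So along a sequence $\epsilon\to0$ we have $e(\epsilon)-e(\epsilon/2)=o(1/|\log\epsilon|)$.

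For these $\epsilon$, choose $\Lambda$ with $E_\epsilon(\Lambda)$ sufficiently close to $e(\epsilon)$. Let $\mu$ be its area measure and put $\nu=\epsilon|\mathrm{II}|\mu$. Comparison with $E_{\epsilon/2}$ gives
$$\nu(S^5)\,|\log\epsilon|\to0.\tag{3.4}$$

Under the flow of $X_h$, the derivative of $|\mathrm{II}|\,d\mu$ is bounded by $C(|\mathrm{II}||h|_2+|h|_3)\,d\mu$. Only horizontal derivatives occur, because the projected variation field is $i\nabla^\xi h$ and we differentiate along $\Lambda$.

For fixed $\epsilon$, the functions $h_{x,s,r}$ with $s\ge\epsilon$ are bounded in $C^\infty$, so the second-order remainders are uniform. Apply almost minimality to their $G$-averages. If $E_\epsilon(\Lambda)-e(\epsilon)$ is small enough, (3.3) gives
$$\Theta(x,s)\le C\Theta(x,r)+C\!\int_{B_r(x)}\!\frac{d\nu}{(s+d)^2}+C\epsilon\!\int_{B_r(x)}\!\frac{d\mu}{(s+d)^3}+\epsilon,\tag{3.5}$$
where $\Theta=\Theta_{|\Lambda|}$ and $d=d(x,\cdot)$.

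Fix a large absolute constant $K$, a number $b>0$ and a radius $r$. Let
$$Z=\{x:\Theta(x,K\epsilon)\ge b,\ \Theta(x,r)\le b/K\}.$$
For $x\in Z$, let $s(x)\in[K\epsilon,r/2]$ be the largest radius below $r$ at which $\Theta(x,\cdot)\ge b$. Then $\Theta(x,t)\le b$ for $s(x)\le t\le r$.

At $s=s(x)$, the first and third terms on the right of (3.5) are at most $Cb/K$. So for small $\epsilon$,
$$b\le C\int\frac{d\nu(y)}{(s(x)+d(x,y))^2}.$$
For every $y$ and $t\le r/2$, the set $\{x\in Z:s(x)+d(x,y)\le t\}$ has measure at most $4bt^2$. Integrating over $Z$ and using (3.4) therefore gives $\mu(Z)\to0$.

Next put $s=K\epsilon$. If $\Theta(x,s)<b$, the Michael–Simon inequality, applied to a cutoff function, gives
$$\mu(B_{s/4}(x))\le C\sqrt b\int_{B_{s/2}(x)}(1+s|\mathrm{II}|)\,d\mu.$$
Summing over a net with bounded overlap gives $\mu\{\Theta(\cdot,s)<b\}\le C\sqrt b$.

Hence a limit $V$ satisfies $\|V\|\{\Theta_V(\cdot,r)<b/K\}\le C\sqrt b$ for all small $r$. By Fatou's lemma, $\limsup_{r\to0}\Theta_V>0$ almost everywhere. Applying (3.3) to $V$ replaces $\limsup$ by $\liminf$. ∎

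Fix this sequence. Passing to a subsequence, the currents $[\Lambda_i]$ converge to an integral cycle $T$. Put $S=\operatorname{spt}\|V\|$.

## 4. Blow-ups and multiplicity one

Let $\mathbb H=\{(w,\zeta)\in\mathbb C^2\times\mathbb C:\zeta=|w|^2/2+it,\ t\in\mathbb R\}$ be the Heisenberg group. Its contact planes are given by $d\zeta=\langle dw,w\rangle$ and carry the metric $|dw|^2$. We identify them with $\mathbb C^2$ by $dw$. The dilations are $(w,\zeta)\mapsto(rw,r^2\zeta)$. For $y\in\mathbb H$ put
$$\zeta_y=\zeta+\overline{\zeta(y)}-\langle w,w(y)\rangle,\qquad\alpha_y=\arg\zeta_y,\qquad d(y,\cdot)=|\zeta_y|^{1/2}.$$

To rescale $S^5$ at $x$, rotate $x$ to $(0,0,1)$, apply the Cayley map
$$w=\frac{2(z_1,z_2)}{1+z_3},\qquad\zeta=\frac{2(1-z_3)}{1+z_3},$$
and dilate by $1/r$. As $r\to0$, the rescaled horizontal metrics converge to $|dw|^2$, and $r^{-2}(1-\langle\cdot,y\rangle)$ converges to $\zeta_y$. Formula (3.1) becomes
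$$\mathcal D\arg(\zeta_y+s)=2|\nabla^P\arg(\zeta_y+s)|^2+\frac{2s}{|\zeta_y+s|^2}.\tag{4.1}$$

Let $\mathcal W$ consist of all limits $(W,T_W)$ of rescalings of $(V,T)$ at points $x_j\in S$ and scales $r_j\to0$. By diagonal arguments, $\mathcal W$ is closed under limits and under rescaling at support points. Its members have the following three properties.

**(W1)** $(W,T_W)$ is a limit of rescalings $\Gamma_j$ of surfaces $\Lambda_{i(j)}$ such that
$$\liminf_j\bigl[\operatorname{Area}(\phi_j\Gamma_j\cap K)-\operatorname{Area}(\Gamma_j\cap K)\bigr]\ge0$$
for all contact isotopies $\phi_j$ supported in a fixed compact set $K$. In particular $W$ is stationary.

To see this, choose $i(j)$ with $\operatorname{Area}(\Lambda_{i(j)})-M=o(r_j^2)$, and perform each deformation in three disjoint translates of a small ball.

**(W2)** $\displaystyle\int\frac{2\,d\|W\|}{(1+|\zeta|)^2}\le M<8\pi$, and $\Theta_W\le C$. A plane through $0$ contributes $4\pi$ to this integral.

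**(W3)** $\int|\nabla^P\alpha_y|^2dW\le M/2$ for every $y$.

The last two follow from (3.2) and Fatou's lemma. The bounds $\Theta_V\le C$ and (W3) also hold for $V$.

Call $W$ *conical at $y$* if $\nabla^P\alpha_y=0$ on its support away from $y$. By (W3), every tangent is conical at $0$. Call a point *flat* if some tangent there is $(|P|,\pm[P])$ for a Legendrian plane $P$.

**Proposition 4.1.** *Let $(W,T_W)$ be $(V,T)$ or a member of $\mathcal W$. Then almost every point is flat and $W=|T_W|$. Moreover $c\le\Theta_W(y,r)\le C$ at support points, for $r\le1/10$ in the case of $V$ and for all $r$ otherwise.*

*Proof.* We first treat $V$. Once its flat points are known to be dense, (3.3) gives the uniform lower bound. That bound passes to $\mathcal W$, and the same proof then applies there.

In both cases the measure is asymptotically doubling almost everywhere, so Lebesgue differentiation holds for our balls.

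*Step 1: typical tangents.* At a Lebesgue point of the distribution of planes, a tangent has the form $\tau\otimes\varpi$. Here $\tau\ne0$ is its mass measure and $\varpi$ is a fixed probability measure on Lagrangian planes.

By (W3) and Egorov's theorem, $\int_{B_r(y)}|\nabla^P\alpha_y|^2dW\to0$ uniformly for $y$ in sets of nearly full measure. At a density point of such a set, tangents are conical at every point of their support.

Let $y,y'\in\operatorname{spt}\tau$ have coordinates $w\ne w'$, and let $P\in\operatorname{spt}\varpi$. Conicality at $y$ says that $\langle e,w'-w\rangle/\zeta_y(y')$ is real for all $e\in P$. Conicality at $y'$ says the same with the denominator conjugated. Since $\operatorname{Re}\zeta_y(y')>0$, it follows that $\zeta_y(y')$ is real and $w'-w\in P$.

Thus any two support points lie on a common vertical line or on a common left translate of $P$. Both are equivalence relations, so one of them holds for all pairs. Hence $\tau$ is carried by the vertical axis or by $P$. In the second case $P$ is unique, because $\tau(B_r)\le Cr^2$ excludes a horizontal line.

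*Step 2: the axis is impossible.* On the axis, $\mathcal D(h(t))=2h'(t)$. So stationarity gives $\tau=c\,dt$.

Choose a small compactly supported curve $\gamma:\mathbb R\to\mathbb C^2$ with $\int\operatorname{Im}\langle\gamma',\gamma\rangle\,dt>0$. Move the axis through transverse curves to $t\mapsto(\gamma(t),t)$. Along a transverse curve one can freely prescribe the value, the horizontal gradient and the symmetric horizontal Hessian of a Hamiltonian. So the motion extends to a compactly supported contact isotopy whose final differential on $\xi$ along the axis is $\sqrt\kappa\,\mathrm{Id}$, where $\kappa=1-\operatorname{Im}\langle\gamma',\gamma\rangle$.

The mass changes by $c\int(\kappa-1)\,dt<0$, contradicting (W1).

*Step 3: the multiplicity is one.* Take $P=\mathbb R^2$, with coordinates $w=q+ip$ and $u=(q\cdot p-t)/2$. The contact form is $du-p\,dq$, and contact flows have the form
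$$\dot q=-h_p,\qquad\dot p=h_q+ph_u,\qquad\dot u=h-p\cdot h_p.$$
Hamiltonians linear in $p$ give all vector fields along $P$. So the tangent is $\theta|P|$ with $\theta$ constant, and $0<\theta<2$ by (W2).

Let $\chi_1(q)$ be a radial cutoff supported in the unit disc and equal to 1 near $0$. Let $\chi_2(p,u)$ be a cutoff equal to 1 on a large ball. Take $\Gamma_j\to\theta|P|$ as in (W1). Let $\Gamma_j'$ be the part of $\Gamma_j$ where $(p,u)\in\operatorname{spt}\chi_2$, and let $n_j(q)$ count its points over $q$. The mean of $n_j$ on the unit disc tends to $\theta$.

We claim that $\{|q|<1:n_j(q)<\theta\}$ has measure $o(1)$. Suppose not. Then Sard's and Fubini's theorems give, along a subsequence, an integer $n<\theta$ and regular values $q_j$ such that:

- exactly $n$ points of $\Gamma_j'$ lie over $q_j$, all at distance $o(1)$ from $P$;
- $\int_{\Gamma_j'\cap\{|q|<3\}}|q-q_j|^{-3/2}\le C$.

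Translate $q_j$ to $0$. Let $\phi_\delta$ be the time-one map of $\chi_1\chi_2\rho$, where $\rho=\sqrt{|q|^2+\delta^2}$. Write $(q,\delta)=\rho v$ with $v=(v',v_3)\in S^2$. Since $\dot q=-\rho\,\partial_p(\chi_1\chi_2)$ and $\partial_q\rho=v'$, the flow equations are smooth in $(\rho,v,p,u)$ up to $\rho=0$.

Hence $\phi_\delta=\Psi(\rho,v,p,u)$ for a smooth map $\Psi$, and $\Psi(0,v,0,0)=(0,v',0)$. On $q\ne0$, the map $\phi_0$ has 2-Jacobian at most $C(1+1/|q|)$, because $q/|q|$ has rank one.

Fix $j$ and let $\delta\to0$. Near each of the $n$ points, $\Gamma_j$ is a graph over $q$. In the variables $(\rho,v,p,u)$, this graph converges as a varifold to its version at $\delta=0$ plus one hemisphere $\{\rho=0,v_3\ge0\}$.

Now let $j\to\infty$. The integral bound makes the Jacobians of $\phi_0$ uniformly integrable. So, for suitable $\delta_j$,
$$|\phi_{\delta_j}\Gamma_j|\longrightarrow\theta\,\bigl|j^1k(\mathbb R^2\setminus0)\bigr|+n|D|,$$
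where $k=\chi_1|q|$ and $D=\{q=u=0,\ |p|\le1\}$.

Apply the shear $(q,p,u)\mapsto(q+ap,p,u+a|p|^2/2)$ with small $a>0$. Afterwards, $D$ is a graph over $|q|\le a$ and the rest is a graph over $|q|>a$. Then apply $(q,p,u)\mapsto(q,\eta p,\eta u)$. These flows have Hamiltonians proportional to $|p|^2$ and $u$. They still fix $P$ pointwise after being cut off far away.

As $\eta\to0$, the mass change relative to $\theta|P|$ tends to $-(\theta-n)\pi a^2<0$. This contradicts (W1) and proves the claim.

Since $n_j$ is integer valued with mean tending to $\theta<2$, the claim gives $\theta=1$ and $n_j\to1$ in $L^1$.

*Step 4: no cancellation.* Project the current $\chi_2[\Gamma_j]$ to the unit $q$-disc. The resulting function has total variation at most $\int_{\Gamma_j\cap\{|q|<1\}}|d\chi_2|\to0$. Its absolute value is 1 outside a set of measure $o(1)$. So a subsequence converges in $L^1$ to $\pm1$, and the tangent current is $\pm[P]$.

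Thus almost every point is flat. Lower semicontinuity of mass gives $d\|T_W\|/d\|W\|=1$ almost everywhere. Reshetnyak's continuity theorem then gives $W=|T_W|$. ∎

## 5. The limit cannot split

A *splitting* of a cycle $T'$ in an open set is a decomposition $T'=T^1+T^2$ there into integral cycles with $\|T'\|=\|T^1\|+\|T^2\|$. By Proposition 4.1, splittings pass to blow-up limits without loss of mass.

By the constancy theorem, a plane of multiplicity one has no nontrivial splitting. In particular, the two parts of a splitting of $T$ or $T_W$ are mutually singular.

**Lemma 5.1.** *Let $W\in\mathcal W$ be conical at $0$.*

*(a) If $0$ is flat, then $W$ is a plane.*

*(b) Every nonzero support point is flat and lies off the vertical axis.*

*Proof.* Write $\alpha=\alpha_0$. We have $\nabla^\xi\alpha=iw/\bar\zeta$, so conicality means $\zeta w\in P$. A cycle tangent to a smooth vector field is invariant under its flow, by Cartan's formula. Thus, off the axis, $T_W$ is invariant under
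$$(w,\zeta)\mapsto(e^{(1+i\tan\alpha)s}w,\ e^{2s}\zeta).\tag{5.1}$$
Since $d\alpha=0$ on the tangent planes, this flow multiplies area by $e^{2s}$ and rotates the planes by $e^{is\tan\alpha}$. The axis has zero mass, because $T_W$ is rectifiable.

(a) The ratio $r^{-2}\|W\|(B_r\cap\{|\alpha|>\delta\})$ is independent of $r$, and flatness makes it zero. Hence $\alpha=0$ on $W$. So $W$ is dilation invariant and equals its tangent.

(b) Let $W'$ be a tangent at a support point $y\ne0$. It is nonzero and conical at $0$, so its planes contain $\zeta w$.

If $w(y)=0$, then $\zeta(y)$ is imaginary. Rescaling the conicality condition for $W$ shows that the planes of $W'$ also contain $iw$. They are Lagrangian, so $|w|^2\operatorname{Re}\zeta=0$. This puts $W'$ on the axis, which is impossible.

Thus $e=\zeta(y)w(y)\ne0$, and every plane of $W'$ contains $e$. Invariance under (5.1) now forces $\alpha=0$ on $W'$. So $W'$ is a Euclidean cone in $\{t=0\}\cong\mathbb C^2$. It is invariant under translation by $e$, and it lies in $\{\operatorname{Im}\langle w,e\rangle=0\}$.

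Therefore $W'$ is a sum of half-planes with edge $\mathbb Re$. Their number, counted with multiplicity, is even because $T_{W'}$ is a cycle. It is less than four by (W2). Stationarity makes the two half-planes opposite. ∎

**Lemma 5.2.** *Let $W_j\to W$, where the $W_j$ lie in $\mathcal W$ or are rescalings of $V$ at scales tending to zero. Let $y$ be a flat point of $W$, and suppose $T_{W_j}=T^1_j+T^2_j$ are splittings in a fixed neighbourhood of $y$. Then the two supports cannot both contain points converging to $y$.*

*Proof.* After a further slow rescaling, we may assume $W=|P|$ and $y=0$. Fix a cutoff $\chi$ equal to 1 near $0$, and write
$$\mathcal D\bigl(\chi\arg(\zeta_x+s)\bigr)=\chi\,\mathcal D\arg(\zeta_x+s)+R_{x,s}.$$
The remainder is continuous in $(x,s)$ near $(0,0)$. By (4.1), $\int R_{0,0}\,d|P|=-4\pi$.

Let $x_j\to0$ be flat points of $W_j$. Use stationarity, and let $s\to0$ along the scales of a planar tangent at $x_j$. Fatou's lemma gives
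$$4\pi+2\int\chi|\nabla^P\alpha_{x_j}|^2dW_j\le-\int R_{x_j,0}\,dW_j=4\pi+o(1).$$
For rescalings of $V$ we use (3.1) instead, which adds only an $o(1)$ error.

So the scale-invariant integral on the left tends to zero. Flat points are dense. Hence every limit of rescalings of $W_j$, with centres and scales tending to zero, is conical at all its support points. By Proposition 4.1 and Lemma 5.1(a), every such limit is a plane of multiplicity one.

Suppose the lemma fails. Choose $x_j^k\to0$ at which $T_j^k$ has relative density one, and put $s_j=d(x_j^1,x_j^2)$. One part carries at least half the mass of $B_{s_j}(x^1_j)$. After relabelling, the density bounds show that $T_j^2$ carries at least a fixed fraction $c_0\in(0,1/2)$ of the mass of $B_{2s_j}(x_j^1)$.

Halve the radius until this fraction first falls below $c_0$, at radius $r_j$. Both parts then have mass at least $cr_j^2$ in $B_{2r_j}(x^1_j)$. Rescaling there produces a nontrivial splitting of a plane, a contradiction. ∎

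**Lemma 5.3.** *If $W\in\mathcal W$ is conical at $0$, then $\operatorname{spt}\|W\|\setminus0$ is connected.*

*Proof.* The current $T_W$ is the flow-out under (5.1) of an integral 1-cycle in $\{|\zeta|=1\}$. Decompose this cycle into simple closed Lipschitz curves [F, 4.2.25].

The flow-out of any one curve splits off from $T_W$ in $\mathbb H\setminus0$. By Lemmas 5.1(b) and 5.2, its support is disjoint from the rest there. So it is stationary there.

On this piece $\alpha$ is constant. Put $c=\tan\alpha$ and parametrize it as
$$w=r^{1+ic}\gamma(\vartheta),\qquad|\gamma|=|\gamma'|=1,\quad\langle\gamma',\gamma\rangle=0,\quad\vartheta\in\mathbb R/L\mathbb Z.$$
Its area element is $d|\zeta|\,d\vartheta=r\,dr\,d\vartheta/\cos\alpha$. So it contributes $2L$ to (W2).

Test stationarity with $h=\chi(|w|)\,l(w)$, where $l$ is real linear and $\chi\in C_c^\infty(0,\infty)$. We have $\mathcal Dh=\sum_j\operatorname{Hess}h(e_j,ie_j)$, with $e_1=e^{i\alpha}r^{ic}\gamma$ and $e_2=r^{ic}\gamma'$. This gives
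$$\mathcal Dh=l\Bigl(\bigl[ie^{2i\alpha}\chi'-\sin\alpha\cos\alpha\,(r\chi''-\chi')\bigr]r^{ic}\gamma\Bigr).$$
Integration by parts in $r$ yields
$$0=l\Bigl(ie^{-i\alpha}\int r^{1+ic}\chi'\,dr\ \int\gamma\,d\vartheta\Bigr).$$
Hence $\int\gamma\,d\vartheta=0$, and Wirtinger's inequality gives $L\ge2\pi$. Each curve therefore contributes at least $4\pi$ to (W2), so there is only one. ∎

**Proposition 5.4.** *If $T=T^1+T^2$ is a splitting in an open set $U\subset S^5$, then the two supports are disjoint in $U$, and each $|T^k|$ is stationary in $U$. If $U=S^5$, one part is zero. In particular, $S$ is connected.*

*Proof.* Let $x\in S\cap U$. Along any blow-up sequence at $x$, the two rescaled supports subconverge to closed sets. By the density bounds, their union is the support of a tangent. By Lemmas 5.1(b) and 5.2, they are disjoint away from $0$. By Lemma 5.3, one of them lies in $\{0\}$.

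Consequently, for all small $r$, the annulus $\{r\le d(x,\cdot)\le4r\}$ meets only one support, while $\{r\le d(x,\cdot)\le2r\}$ meets $S$. Overlapping annuli must meet the same support. So the other part vanishes near $x$. This proves the first assertion.

If $U=S^5$, each nonzero part is stationary and has a flat point. Letting $a$ approach that point in (3.2) shows that its mass is at least $4\pi$. Since $M<8\pi$, one part vanishes. ∎

## 6. Parametrizing the limit

Embed $N=S^5/G$ isometrically in a Euclidean space. Let $\bar T$ be the quotient of $T$. It has mass $m=M/3$, which is positive by Lemma 2.1. Proposition 5.4 applies to $\bar T$ by lifting.

**Proposition 6.1.** *There is a map $f:\Sigma\to N$ satisfying the hypotheses of Theorem PR, where $\Sigma$ is a sphere or a torus, such that $f_\#[\Sigma]=\bar T$ and $\operatorname{Area}(f)=m$.*

*Proof.* Parametrize $\Lambda_i/G$ conformally by $f_i:\mathbb C/(\mathbb Z+\tau_i\mathbb Z)\to N$, with $\tau_i$ in the standard fundamental domain. The energies are bounded.

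*Step 1: a nonconstant weak limit.* Choose a compactly supported mollifier $\eta$ such that $\sum_{k\in\mathbb Z}\eta(x+k,y)$ is independent of $x$. Put $F_i(\cdot,t)=f_i*\eta_t$ for $0<t\le1$, and $\delta_i=\sup t|\nabla F_i|$.

The map $F_i(\cdot,1)$ has rank at most one. Also $|\nabla F_i|\le\min(Cg_i,\delta_i/t)$, where $g_i$ is the local maximal function of $|\nabla f_i|$. So $F_i$ fills the cycle $[\Lambda_i/G]$ with volume at most
$$C\iint\min(g_i,\delta_i/t)^3\le C\delta_i\int g_i^2\le C\delta_i.$$
Since $\bar T\ne0$, the $\delta_i$ are bounded below.

Choose $(x_i,t_i)$ with $t_i|\nabla F_i(x_i,t_i)|\ge c$, and dilate the domains by $1/t_i$ about $x_i$. A subsequence of the domains converges to a plane, cylinder or torus $\Omega$. The maps converge weakly in $W^{1,2}_{\rm loc}$ to a nonconstant horizontal map $f$. Their area measures converge to a measure $\nu\ge\frac12|\nabla f|^2dx$.

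*Step 2: no loss of area.* For a Borel set $A\Subset\Omega$, define a current $T_A$ by evaluating on $A$ the limits of the measures $f_i^*\sigma$, where $\sigma$ ranges over 2-forms. Then
$$\mathbf M(T_A)\le\nu(A),\qquad\mathbf M(\bar T-T_A)\le m-\nu(A).$$
Both are equalities, because $\mathbf M(\bar T)=m$.

For almost every square $Q$, a subsequence of the boundary traces is bounded in $W^{1,2}$ and converges uniformly. Therefore $R_Q=T_Q-f_\#[Q]$ is an integral cycle of mass at most $2\nu(Q)$.

Shrinking $Q$ to a point $x$ shows that $T_{\{x\}}$ is an integral cycle that splits off from $\bar T$. By Proposition 5.4, $\nu\{x\}$ is $0$ or $m$. The second value is impossible since $f$ is nonconstant. So $\nu$ has no atoms.

We finish with the concentration–compactness argument of P.-L. Lions. The isoperimetric inequality gives
$$|R_Q(\sigma)|\le C\|d\sigma\|_\infty\,\nu(Q)^{3/2}.$$
Summing over finer and finer subdivisions gives $R_Q=0$. Hence
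$$\nu(A)=\mathbf M(f_\#[A])\le\operatorname{Area}(f|_A)\le\tfrac12\int_A|\nabla f|^2\le\nu(A).$$
Thus $f$ is weakly conformal, and the varifold of $f|_A$ is $|f_\#[A]|$.

If $\Omega$ is a plane or cylinder, $f$ extends to a $W^{1,2}$ map on $\Sigma=S^2$. Otherwise put $\Sigma=\Omega$. The nonzero cycle $f_\#[\Sigma]$ splits off from $\bar T$, so it equals $\bar T$.

*Step 3: localization and continuity.* For almost every smooth domain $\omega$,
$$\bar T=f_\#[\omega]+f_\#[\Sigma\setminus\omega]$$
is a splitting outside $f(\partial\omega)$. Proposition 5.4 gives the required stationarity.

For $\omega$ in a coordinate disc, one may even test with functions that are only locally constant near $f(\partial\omega)$. Indeed, $\mathcal D1=0$, and if $\omega$ is connected, each complementary component has a single boundary circle. Subtract the identities for those components from the identity for $\Sigma$.

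Finally, the Courant–Lebesgue lemma gives arbitrarily small discs $B$ about any point for which $f(\partial B)$ has small diameter. If $\operatorname{spt}f_\#[B]$ reached distance $2r$ from $f(\partial B)$, then (3.3) at a nearby flat point would give $\operatorname{Area}(f|_B)\ge cr^2$. So for small $B$, $\nabla f=0$ almost everywhere on the part of $B$ where $\operatorname{dist}(f,f(\partial B))>2r$. That part is therefore null, and $f$ is continuous. ∎

## 7. Proof of Theorem 2

By Theorem PR, $f$ is a smooth immersion outside a finite set.

**The map $f$ is injective.** Suppose $f(x)=f(x')=y$ with $x\ne x'$. The fibre over $y$ is countable. So there is a small disc $B\ni x$ with $x'\notin\bar B$ and $y\notin f(\partial B)$. The supports of $f_\#[B]$ and $f_\#[\Sigma\setminus B]$ both contain $y$, contradicting Proposition 5.4.

**There are no singular points.** Since $f$ is a homeomorphism onto $S/G$, its tangent cones belong to $\mathcal W$. Property (W2) excludes multiple planes, and hence branch points.

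Suppose a tangent is a Schoen–Wolfson cone. By Proposition 4.1 and (W1), it is a limit with multiplicity one, as a varifold and as a current, of rescalings of the $\Lambda_i$. Heisenberg dilations extend to contact isotopies of $S^5$, so Lemma 2.2 applies away from the vertex. The Cayley map changes angles by a continuous real function. Thus the angle of the cone has degree zero, contradicting $k\ne l$.

**The limit is a minimal torus.** We now know that $S$ is a smooth connected surface. It is a connected threefold cover of $\Sigma$, so $\Sigma$ is a torus. By Lemma 2.2, $\beta$ is real valued on $S$. It is harmonic by stationarity, hence constant. So $S$ is minimal.

**It is the Clifford torus.** We follow Urbano's argument [U]. The surface $S$ minimizes area under equivariant contact isotopies. Oh's second variation formula [O1] gives
$$\int_{S/G}\bigl((\Delta h)^2-6|\nabla h|^2\bigr)\ge0\quad\text{for all }h.$$
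Hence $\lambda_1(S/G)\ge6$.

For a traceless Hermitian matrix $A$, put $h_A=\langle Az,z\rangle$. Since $\Delta z=-2z$ and the frame $(z,e_1,e_2)$ is unitary, $\Delta h_A=-6h_A$. The first nonzero eigenvalue of a torus has multiplicity at most six [B]. So the kernel of $A\mapsto h_A$ has dimension at least two.

For $A$ in this kernel, $iAz$ is a Killing field tangent to $S$, and it vanishes identically only if $A=0$. Killing fields on a torus commute. Hence, after a unitary change of coordinates, the kernel consists of all traceless diagonal matrices.

Therefore $|z_1|=|z_2|=|z_3|$ on $S$. The Legendrian condition makes $\arg(z_1z_2z_3)$ constant. So $S$ is a unitary image of $\Lambda_0$, and $M=4\pi^2/\sqrt3$.

**Equality.** Any $\Lambda\in\mathcal C$ of area $M$ is a smooth minimizer with a real-valued angle. It is therefore minimal, and the preceding argument shows that it is a unitary image of $\Lambda_0$. This proves Theorem 2, and with it Theorem 1. ∎

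## References

- [AM] M. Abreu, L. Macarini, *Remarks on Lagrangian intersections in toric manifolds*, arXiv:1105.0640.
- [B] G. Besson, *Sur la multiplicité de la première valeur propre des surfaces riemanniennes*, Ann. Inst. Fourier 30 (1980).
- [DE] G. Dimitroglou Rizell, J. Evans, *Lagrangian surplusection phenomena*, arXiv:2408.14883.
- [DKM] J. Dorfmeister, S. Kobayashi, H. Ma, *Ruh–Vilms theorems for minimal surfaces without complex points and minimal Lagrangian surfaces in ℂP²*, arXiv, 2019.
- [F] H. Federer, *Geometric Measure Theory*, Springer, 1969.
- [G] E. Goldstein, *Some estimates related to Oh's conjecture for the Clifford tori in ℂPⁿ*, arXiv:math/0311460.
- [GKS] S. Guillermou, M. Kashiwara, P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).
- [IOS] H. Iriyeh, H. Ono, T. Sakai, *Integral geometry and Hamiltonian volume minimizing property of a totally geodesic Lagrangian torus in S²×S²*, arXiv:math/0310432.
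- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [LMY] Y. Luo, H. Ma, J. Yin, *Uniqueness of embedded minimal Lagrangian tori in ℂP²*, arXiv:2609.18749.
- [LY] J. Lee, E. Yeon, *The Lagrangian Willmore conjecture in ℂ²*, arXiv:2611.39701.
- [O1] Y.-G. Oh, *Second variation and stabilities of minimal Lagrangian submanifolds in Kähler manifolds*, Invent. Math. 101 (1990).
- [O2] Y.-G. Oh, *Volume minimization of Lagrangian submanifolds under Hamiltonian deformations*, Math. Z. 212 (1993).
- [PR] A. Pigati, T. Rivière, *A variational theory for the area of Legendrian surfaces*, arXiv:2405.06955.
- [Rit] A. Ritter, *Circle actions, quantum cohomology, and the Fukaya category of Fano toric varieties*, arXiv:1406.7174.
- [Riv] T. Rivière, *Area variations under Legendrian constraint*, arXiv:2306.10633.
- [RS] A. Ritter, I. Smith, *The monotone wrapped Fukaya category and the open-closed string map*, arXiv:1201.5880.
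- [SW] R. Schoen, J. Wolfson, *Minimizing area among Lagrangian surfaces: the mapping problem*, J. Differential Geom. 58 (2001).
- [TZ] D. Treumann, E. Zaslow, *Cubic planar graphs and Legendrian surface theory*, Adv. Theor. Math. Phys. 22 (2018).
- [U] F. Urbano, *Index of Lagrangian submanifolds of ℂPⁿ and the Laplacian of 1-forms*, Geom. Dedicata 48 (1993).
- [WXZ] P. Wang, Z. Xie, C. Zhao, *A proof of the Willmore-type conjecture in ℂP²*, arXiv:2609.26721.
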